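# Every set of $n$ points in general position has $\Omega(n^{12/7})$ empty hexagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heule and Scheucher proved that every set of $n\ge 30$ points in general position in the plane contains an empty convex hexagon. We show that it contains at least $cn^{12/7}$ of them, for an absolute constant $c>0$. The best previous lower bound was linear. For point sets whose empty convex polygons have bounded size, we obtain the optimal order $n^2$.

## 1. Introduction

Let $P$ be a finite planar point set in general position, that is, with no three points collinear. A set $S\subseteq P$ is an *island* if $P\cap\operatorname{conv}S=S$. A *hole* is an island in convex position, and a *$k$-hole* is a hole with $k$ points. Every subset of a hole is a hole. Let $h_k(n)$ be the minimum number of $k$-holes in a set of $n$ points.

**Previous results.** Horton [10] showed that $h_7(n)=0$. Gerken [8] and Nicolás [11] proved that $h_6(n)>0$ for large $n$. Heule and Scheucher [9] proved this for all $n\ge30$, matching a 29-point example of Overmars [13].

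The threshold 30 cannot be lowered, so the remaining question is how many hexagons are forced. Valtr [14] proved $h_6(n)\ge n/229-4$. Combined with [9], his Theorem 2 gives $h_6(n)\ge (n-60)/13$. Bárány and Valtr [4] proved $h_6(n)\le 0.2006n^2+o(n^2)$.

For pentagons, Aichholzer et al. [1] obtained the first superlinear bound, and Astudillo-Marbán and Solé-Pi [2] improved it to $\Omega(n^{20/11})$. For hexagons, both [2] and the October 2026 paper of Nicolás [12] record that no superlinear bound is known.

**New results.**

**Theorem 1.** *There is an absolute constant $c>0$ such that $h_6(n)\ge c\,n^{12/7}$ for all $n\ge30$.*

**Theorem 2.** *There are absolute constants $c',C>0$ with the following property. Let $\ell\ge1$ be an integer, and let $P'\subseteq P$ have $N\ge C\ell$ points. If every hole of $P$ contains at most $\ell$ points of $P'$, then $P$ has at least $c'N^2/\ell^2$ six-holes.*

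Horton sets have no 7-hole and have $O(n^2)$ six-holes [3]. Hence, for each fixed $k\ge7$, the minimum number of 6-holes in an $n$-point set with no $k$-hole is $\Theta(n^2)$. The conjectured quadratic bound for arbitrary sets remains open.

The proof uses two external results: the empty hexagon theorem and the cutting lemma, which is stated in Section 6. The value 30 matters only for the range of $n$ in Theorem 1, so the asymptotic bounds do not depend on a computer proof. One step uses compactness, and we do not compute the constants.

**Outline.** We cut the space of lines into about $N^2/\ell^2$ regions. We show that a constant fraction of them contain a line through two vertices of a 6-hole. In a region with no such line, we examine the dual arrangement near a typical vertex and find a large grid (Sections 3 and 4). The grid then forces a large hole (Section 5).

The alternative "a crossing hole or a large convex set" has an analogue for pentagons in [1]. Building new holes on edges of existing ones is used for pentagons in [2, 12]. We also use Clarkson–Shor sampling [7], a local limit in the spirit of Benjamini and Schramm [5], and the shrinking argument of [9, §4.1].

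## 2. Duality and frames

Choose coordinates so that the points $p=(X_p,Y_p)$ of $P$ have distinct first coordinates. Identify the line $Y=sX+h$ with the point $(s,h)$ of the *dual plane*. The lines through $p$ form a dual line $p^*$ of slope $-X_p$.

The line through $p$ and $q$ is the *vertex* $[pq]=p^*\cap q^*$. No two dual lines of $P$ are parallel, and no three are concurrent. The height $Y_p-sX_p-h$ of a point above a line is affine in the point and affine in the line.

We need one elementary fact.

**(D)** *If $U$ lies entirely to the left of $W$, $\alpha\in\operatorname{conv}U$ and $\beta\in\operatorname{conv}W$, then $[\alpha\beta]\in\operatorname{conv}\{[uw]:u\in U,\ w\in W\}$.*

Indeed, the slope of $[\alpha\beta]$ is a convex combination of the slopes of the lines $[u\beta]$, and all these lines belong to $\beta^*$. Now apply the same argument to each $[u\beta]$.

A *frame* is a compact convex polygon $\Delta$ in the dual plane, with no vertex $[pq]$ of $P$ on its boundary, together with two boundary points $\lambda^-,\lambda^+$. Let $P_0$ be the set of points of $P$ strictly above $\lambda^-$ and strictly below $\lambda^+$. It is an island. For distinct $p,q\in P_0$, write

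- $p\prec q$ if $[pq]\in\Delta$ and $p$ is left of $q$;
- $p\rhd q$ if $p$ is strictly above every line of $\Delta$ through $q$.

For sets, $U\prec W$ means that $u\prec w$ for all $u\in U$ and $w\in W$.

The boundary of $\Delta$ consists of two arcs from $\lambda^-$ to $\lambda^+$. Call the clockwise one arc 1 and the other arc 2. For $p\in P_0$, the *chord* $p^*\cap\Delta$ has one endpoint on each arc, so each arc orders $P_0$ linearly.

If two chords cross, arc 1 meets their two leftward rays, and it meets the ray of larger slope first. Thus $p\prec q$ exactly when $p$ precedes $q$ on arc 1 and follows $q$ on arc 2. Similarly, $p\rhd q$ exactly when $p$ follows $q$ on both arcs. This gives the first two facts below, and (D) gives the third.

**(F1)** Both $\prec$ and $\rhd$ are strict partial orders. The words *comparable*, *minimal*, *maximal* and *antichain* will refer to $(P_0,\prec)$.

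**(F2)** Distinct $p,q$ are incomparable if and only if $p\rhd q$ or $q\rhd p$. Also, $p\rhd q$ if and only if $q$ is strictly below every line of $\Delta$ through $p$.

**(F3)** If $z\prec U$ and $y\in P\cap\operatorname{conv}(U\cup\{z\})$ with $y\ne z$, then $z\prec y$. Moreover, $[zy]$ lies in the segment spanned by the vertices $[zu]$, $u\in U$. The mirror statement also holds.

A frame is *hexagon-free* if no line of $\Delta$ passes through two vertices of a 6-hole of $P$. In such a frame, **every hole in $P_0$ with at least six points is an antichain**.

Our main technical result is the following.

**Proposition 3.** *There is an absolute constant $c_0>0$ such that the following holds. If a frame is hexagon-free and $A_0\prec B_0$ with $|A_0|=|B_0|=s$, then some hole of $P$ contains at least $c_0s$ points of $A_0\cup B_0$.*

## 3. A dense subregion

**Lemma 4.** *Let $R\subseteq P_0$ contain sets $U\prec W$, each of size $w_0\ge10$. Then some convex set $\Omega\subseteq\Delta$ meets exactly $m$ dual lines of $R$, where $m\ge\lfloor w_0/10\rfloor$, and contains at least $\delta m^2$ of their vertices. Here $\delta=130^{-2}$.*

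*Proof.* Take the largest $w$ for which there are $E,F\subseteq R$ with $|E|=w$, $|F|=10w$, and $E\prec F$ or $F\prec E$. Then $w\ge\lfloor w_0/10\rfloor$. By symmetry, assume $E\prec F$.

We may take $F$ to be the first $10w$ elements of $\{y\in R:E\prec y\}$ along arc 1. Then any chord of $R$ whose endpoints lie within the span of $F$ on both arcs belongs to $F$.

Delete from $F$ its first $w+1$ and last $w+1$ elements on each arc. The remaining set $F'$ has at least $6w-4\ge w+1$ elements. Let $T_i$ be the subarc of arc $i$ spanned by $F'$, and put $\Omega=\operatorname{conv}(T_1\cup T_2)$. This set contains the chords of $F'$. It therefore contains their crossings with the chords of $E$, which number at least $w^2$.

Consider a chord of $R\setminus F$ that meets $\Omega$.

- Suppose it has an endpoint in $T_i$. On the other arc it then comes before all of $F$ or after all of $F$. Accordingly, it crosses the first $w+1$ or the last $w+1$ chords of $F$ in the order of arc $i$.
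- Otherwise, it comes before one of $T_1,T_2$ and after the other, so it crosses every chord of $F'$.

These possibilities give six groups of chords. Each group lies entirely below or entirely above a fixed set of $w+1$ elements in the order $\prec$. By the maximality of $w$, each group has fewer than $10(w+1)$ members. Hence
$$w\le m\le10w+60(w+1)\le130w. \qquad\square$$

## 4. Finding a grid

Call a point of $P_0$ *inner* if it is neither minimal nor maximal. Call $R\subseteq P_0$ *admissible* if it contains every inner point.

A *$k$-grid* in $R$ is a pair of subsets $A=\{a_1,\dots,a_k\}$ and $B=\{b_1,\dots,b_k\}$ of $R$ with the following properties.

**(G1)** $A\prec B$.

**(G2)** For all $i,j$, the points $a_{i'}$ with $i'<i$ and $b_{j'}$ with $j'<j$ lie above $[a_ib_j]$. Those with $i'>i$ or $j'>j$ lie below it.

**(G3)** Put $Q=\operatorname{conv}\{[ab]:a\in A,\ b\in B\}$. If $y\in R\setminus(A\cup B)$ and $y^*$ meets $Q$, then $y\prec A$ or $B\prec y$.

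**Lemma 5.** *For every $k$ there is $w_0$ with the following property. In a hexagon-free frame, every admissible set $R$ that contains sets $U\prec W$ of size $w_0$ contains a $k$-grid.*

*Proof.* Suppose not. Take a sequence of counterexamples, indexed by $\nu$, with $w_0\to\infty$. Apply Lemma 4 to each, so that $m\to\infty$. We suppress $\nu$ in the notation.

### Step 1. Choosing a typical vertex

Let $R_\Omega$ consist of the $m$ points of $R$ whose dual lines meet $\Omega$. Let $\Gamma$ be the graph on their vertices in $\Omega$, in which consecutive vertices on a dual line are adjacent. It has at least $\delta m^2$ vertices and maximum degree at most 4. So a ball of radius $d$ has at most $5^d$ vertices.

Put $\rho(p)=i/m$ if $p$ is the $i$-th point of $R_\Omega$ from the left. Put $\operatorname{gap}(p,q)=|\rho(p)-\rho(q)|$. In (E2), (E3), (L3) and (L4) below, "side" and "between" refer to the left-to-right order.

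For integers $d,g\ge1$ and a real $\varepsilon>0$, call the following vertices of $\Gamma$ *exceptional*.

- **(E0)** The first and last vertices on each dual line.
- **(E1)** Vertices $[pq]$ with $\operatorname{gap}(p,q)<\varepsilon$.
- **(E2)** Vertices $[tx]$ for which the following holds in one of the two directions along $t^*$. None of the next $g$ vertices $[tx']$ has $x'$ on the same side of $t$ as $x$ and $\operatorname{gap}(t,x')<\operatorname{gap}(t,x)+1/d$.
- **(E3)** Vertices $[tx]$ such that no vertex $[tx']$ within $g$ steps along $t^*$ has $x'$ strictly between $t$ and $x$.
- **(E4)** Vertices $[qr]$ for which there are $p\ne q,r$ and a vertex $\omega\in p^*$ within distance $d$ of $[qr]$, such that neither $[pq]$ nor $[pr]$ is a vertex of $\Gamma$ within $g$ steps of $\omega$ along $p^*$.

There are at most $2m$ vertices of type (E0) and at most $\varepsilon m^2$ of type (E1). To count the others, split the vertices on each dual line into consecutive groups of $g$, allowing one smaller group. There are at most $m(m/g+1)$ groups in all.

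Fix a group on $t^*$, a side of $t$ and a direction. Successive vertices of type (E2) for these choices have gaps increasing by at least $1/d$. So a group accounts for at most $4(d+1)$ vertices of type (E2). It accounts for at most two of type (E3), one for each side.

For (E4), fix the group on $p^*$ containing $\omega$, and let $\sigma$ be the segment it spans. Both $q^*$ and $r^*$ miss $\sigma$. Select each dual line of $R_\Omega$ that misses $\sigma$ independently with probability $1/2$. Consider the face containing $\sigma$ in the arrangement of the selected lines.

Slopes are monotone along the upper and lower boundaries of this face, and these boundaries share at most two corners. Hence the gaps of its corners sum to at most 4.

A dual line separating $\omega$ from $[qr]$ passes through a vertex of a fixed shortest path between them. At most $2d+2$ dual lines pass through vertices of that path. So $[qr]$ is a corner of the face with probability at least $2^{-2d-2}$. Taking expectations, the group accounts for at most $2^{2d+4}/\varepsilon$ vertices that are of type (E4) but not (E1).

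For each $d$, we can therefore choose $\varepsilon_d$ small and then $g_d$ large so that the exceptional set $\mathcal E_d$ satisfies
$$|\mathcal E_d|\le10^{-d}\delta m^2\qquad\text{for all sufficiently large }m.$$
Since $\sum_{d=1}^D5^d10^{-d}<1$ for every $D$, we can choose a root vertex $o$ in each graph so that

$$\text{for every fixed }d,\qquad \operatorname{dist}(o,\mathcal E_d)>d\quad\text{for all large }\nu.\tag{1}$$

### Step 2. Passing to a limit

List $R_\Omega$ as $p_1,p_2,\dots$ in order of the distance from $o$ to the nearest vertex on the dual line. By (1) and (E0), we can walk $i$ steps along a line through $o$ when $\nu$ is large, so $p_i^*$ is within distance $i$ of $o$. Conversely, a line within distance $d$ has index at most $2\cdot5^d$.

By a diagonal argument, pass to a subsequence along which, for all fixed indices:

- the left-to-right order of each pair and the orientation of each triple are eventually constant;
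- each $\rho(p_i)$ converges;
- each $\operatorname{dist}(o,[p_ip_j])$ is eventually constant or tends to infinity, where vertices outside the component of $o$ have infinite distance.

Let $V=\{p_1,p_2,\dots\}$ be the infinite set of labels. A geometric statement about finitely many elements of $V$ means that it holds for all large $\nu$. From now on, $\rho$ and $\operatorname{gap}$ denote the limiting values.

Call distinct $p,q\in V$ *linked*, and call $[pq]$ a *linked vertex*, if its distance from $o$ is eventually constant and finite. Linked points are comparable, because $\Omega\subseteq\Delta$. We establish five properties.

**(L1)** *Let $G$ be a finite set of linked vertices. For large $\nu$, all $y\in R$ whose dual lines meet $\operatorname{conv}G$ belong to a fixed finite subset of $V$. Consequently, only finitely many vertices lie between two linked vertices on a dual line, and all of them are linked.*

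Join the elements of $G$ to $o$ by paths of bounded length. A line meeting $\operatorname{conv}G$ meets the connected union of these paths. If it is a dual line of $R$, it passes through one of their vertices. This proves (L1).

The other four properties follow from (1). Whenever (1) supplies a point whose dual line is at bounded distance from $o$, the same label occurs for infinitely many $\nu$, and we take that label.

**(L2)** *Linked points have different values of $\rho$.* This follows from (E1).

**(L3)** *Let $t$ be linked to $x$ and to $x_1$, and let $\eta>0$. There is $x'$ linked to $t$, on the same side of $t$ as $x_1$, such that $\operatorname{gap}(t,x')\le\operatorname{gap}(t,x_1)+\eta$ and $[tx']$ has larger slope than $[tx]$. The same holds with "smaller slope".*

Start at $[tx_1]$ and repeatedly use the failure of (E2) in the required direction, with $1/d\le\eta/2,\eta/4,\dots$. By (L1), we are past $[tx]$ after finitely many steps.

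**(L4)** *If $t$ and $x$ are linked, some point strictly between them is linked to $t$.* This follows from (E3).

**(L5)** *The relation "equal or not linked", written $\sim$, is an equivalence relation.*

Let $q,r$ be linked, and let $p$ be a third element of $V$. Let $\omega$ be a vertex of $p^*$ nearest to $o$. For a large fixed $d$, the vertex $[qr]$ is within distance $d$ of $\omega$ and is not of type (E4). So $p$ is linked to $q$ or to $r$.

### Step 3. Columns

Let $p\sim q$ be distinct. By (L1), the vertex $[pq]$ does not lie between two linked vertices on $p^*$. Thus the sign of $\operatorname{slope}[pz]-\operatorname{slope}[pq]$ is the same for all $z\not\sim p$. In other words:

**(S)** *Among the points not equivalent to $p$, those to the right of $p$ lie on one side of the line $pq$, and those to the left of $p$ lie on the other side.*

The same statement holds with $q$ in place of $p$. Comparing the two statements shows that, in the left-to-right order, the points not equivalent to $p$ lie either all between $p$ and $q$ or all outside that interval.

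A *column* is a maximal interval of $V$, in the left-to-right order, that is contained in one equivalence class. The columns partition $V$ and are linearly ordered. There are at least two, since $o$ is a linked vertex.

If equivalent points lie in different columns, then some inequivalent point lies between them, and so none lies outside. Hence **points in different columns are linked, unless these columns are the first and the last and are not consecutive**.

Order a column $S$ from top to bottom by declaring $p$ higher than $q$ if $p$ is above $[qz]$, where $z$ is linked to $S$. This is the radial order of $S$ as seen from $z$. By (S), it does not depend on $z$. By (L1), only finitely many points lie between any two points in this order.

### Step 4. Two columns are consecutive

Suppose that between any two columns there is another. Let $V^\circ$ be the union of the columns that are neither first nor last. This set is infinite, and its points in different columns are linked.

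Let $F\subset V^\circ$ be finite. We claim that $P\cap\operatorname{conv}F$ is eventually a fixed finite subset of $V^\circ$. Choose $z^-,z^+\in V^\circ$ in columns strictly before and strictly after all of $F$. By (F3), every $y\in P\cap\operatorname{conv}F$ satisfies $z^-\prec y\prec z^+$. So $y$ is inner and belongs to $R$. Also, $[z^-y]$ lies in the segment spanned by the linked vertices $[z^-f]$, $f\in F$. The claim now follows from (L1).

Take $|F|=30$. The empty hexagon theorem gives a 6-hole of $P$ inside $V^\circ$. It is an antichain, so it lies in one column $S$. Thus $S$ contains three points $u,t,v$ that are consecutive from top to bottom. By (S) and left-right symmetry, we may assume that the line $uv$ separates $t$ from the columns of $V^\circ$ after $S$.

Choose $x_0$ in such a column. Among the points of $P\setminus\{u,v\}$ in the closed triangle $uvx_0$, let $x$ be nearest to the line $uv$. Passing to a subsequence, $x$ is a fixed element of $V^\circ$. The triangle $uvx$ is empty.

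If $x$ were in $S$, it would lie between $u$ and $v$ as seen from $x_0$. It would then equal $t$, which is on the wrong side of $uv$. So $x$ lies in a later column.

Choose $x_1$ in a column strictly between those of $u$ and $x$. By (L2), $\rho(x_1)<\rho(x)$. Apply (L3) at $u$ and at $v$, with $\eta<\rho(x)-\rho(x_1)$. This gives points $x',x''\in V^\circ$, both right of $S$ and left of $x$, with $x'$ above $[ux]$ and $x''$ below $[vx]$.

The triangles $utv$, $ux'x$ and $vx''x$ are attached externally to the three sides of $uvx$. We check that the resulting hexagon has angles less than $\pi$ at $x$, $u$ and $v$.

- At $x$, this holds because $x',u,v,x''$ are all left of $x$.
- At $u$, the points $t$ and $v$ are both below $[ux]$, so the angle from $t$ through $v$ to $x$ is less than $\pi$. By (S), the points $x$ and $x'$ are on the same side of the line $ut$. So the angle stays below $\pi$ when extended to $x'$.
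- At $v$, the argument is symmetric.

The hexagon is therefore convex. In each attached triangle, replace the apex by a point of $P$ in that triangle that is nearest to its base, excluding the endpoints of the base. The three angles do not increase, and all four triangles are now empty. We obtain a 6-hole containing the linked pair $u,x$, a contradiction.

### Step 5. The grid

Let $S,S'$ be consecutive columns, with $S$ on the left. Their points are linked to each other. By (L4), $S'$ has no leftmost point and $S$ has no rightmost point, so both are infinite.

Choose $k$ consecutive points $a_1,\dots,a_k$ of $S$ and $k$ consecutive points $b_1,\dots,b_k$ of $S'$, listed from top to bottom. Then (G1) and (G2) hold.

By (L1), the points $y$ considered in (G3) lie in a fixed finite subset of $V$. A point of $S\setminus A$ or $S'\setminus B$ is strictly above all the lines $[a_ib_j]$ or strictly below all of them, so its dual line misses $Q$. A point $y$ in a column before $S$ is linked to $S$, since $S$ is not the last column. Hence $y\prec A$. Likewise, a point $y$ in a column after $S'$ satisfies $B\prec y$.

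So $R$ contains a $k$-grid for all large $\nu$, contrary to the choice of the sequence. $\square$

## 5. From a grid to a large hole

**Lemma 6.** *Suppose the frame is hexagon-free and an admissible set $R$ contains a $210$-grid. Then there are points $a\rhd a'$ in $R$, both minimal or both maximal, and a hole that contains $a$, $a'$ and every $y\in P_0$ with $a\rhd y\rhd a'$.*

*Proof.* Split $\{1,\dots,210\}$ into 21 intervals of length 10, called *windows*. For windows $I,J$, write
$$a^+=a_{\min I},\qquad a^-=a_{\max I},\qquad b^+=b_{\min J},\qquad b^-=b_{\max J},$$
and put $A_I=\{a_i:i\in I\}$.

Let $Q_{IJ}$ be the set of lines that have $a^+,b^+$ weakly above them and $a^-,b^-$ weakly below them. By (D) and (G2), this is the convex quadrilateral with the four corners $[a^\pm b^\pm]$. By (G2), these quadrilaterals are pairwise disjoint. The set $Q\subseteq\Delta$ contains them and has the same description in terms of $a_1,a_{210},b_1,b_{210}$.

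Define
$$Z_I=\{y\in P_0:\ y\text{ is weakly below }[a^+b]\text{ and weakly above }[a^-b]\text{ for all }b\in B\}.$$
Define $Z'_J$ symmetrically, using the lines $[ab^+]$ and $[ab^-]$ for $a\in A$. Both sets are islands. We record three properties of $Z_I$; their mirror images hold for $Z'_J$.

**(Z1)** We have $Z_I\cap(A\cup B)=A_I$. For $y\in Z_I$ and $b\in B$, the point $y$ is left of $b$, and $[yb]$ lies between $[a^+b]$ and $[a^-b]$. In particular, $Z_I\prec B$.

**(Z2)** Every $y\in Z_I\setminus A_I$ is minimal or satisfies $y\prec A$. Indeed, if $y$ is not minimal, then it is inner and (G3) applies.

**(Z3)** Every line of $Q$ through $a^+$ has all other points of $Z_I$ strictly below it. Every line of $Q$ through $a^-$ has all other points of $Z_I$ strictly above it.

### Step 1. The set $Z_I\cup Z'_J$ is an island

Let $y\in Z_I$ and $y'\in Z'_J$. Since $A\prec y'$, property (Z2) excludes both $y'=y$ and $y'\prec y$. By (Z1), the line $y^*$ joins two opposite sides of $Q_{IJ}$, and $y'^*$ joins the other two. They therefore cross in $Q_{IJ}$. So $Z_I\prec Z'_J$, and (D) gives:

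$$\text{every line meeting both }\operatorname{conv}Z_I\text{ and }\operatorname{conv}Z'_J\text{ belongs to }Q_{IJ}.\tag{2}$$

Suppose some $y\in P\setminus(Z_I\cup Z'_J)$ lies in $\operatorname{conv}(Z_I\cup Z'_J)$. Then $y\in P_0$, and $y$ is interior to a segment $\alpha\beta$ with $\alpha\in\operatorname{conv}Z_I$ and $\beta\in\operatorname{conv}Z'_J$. Put $\mu=[\alpha\beta]\in Q_{IJ}$.

Since $y\notin Z_I$, we may assume by up-down symmetry that $y$ is strictly above some $[a^+b]$. But all of $Z_I\cup Z'_J$, and hence $y$, is weakly below $[a^+b^+]$. So $\lambda=[a^+y]$ belongs to $Q$.

We claim that $a^+$ is left of $y$. This is clear if $\alpha=a^+$. Otherwise $\alpha$ is strictly below $\lambda$ by (Z3), so $\mu$ is strictly above $\lambda$ to the right of $y$. As $a^+\in\lambda$ is weakly above $\mu$, the claim follows.

Thus $a\prec y$ for some $a\in A$. Symmetrically, $y\prec b$ for some $b\in B$. So $y$ is inner and belongs to $R$. Its dual line meets $Q_{IJ}$. By (G2), this is false for the points of $A\cup B$ outside the two windows, so $y\notin A\cup B$. Now (G3) gives $y\prec A$ or $B\prec y$, and both are impossible.

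### Step 2. Recessed points

For $t\in Z_I\setminus\{a^+,a^-\}$, let $K_t$ be the closed convex cone with apex $t$ spanned by $b_1$ and $b_{210}$. Its rays are the right halves of the lines of $Q$ through $t$. Each of these lines has $a^+$ strictly above it and $a^-$ strictly below it. By (2), $K_t$ contains every $\operatorname{conv}Z'_J$, and each ray from $t$ meets at most one of these hulls.

Call $t$ *recessed* if $K_t$ meets a segment $uv$ with $u,v\in Z_I\setminus\{t\}$, where $u=v$ is allowed.

**Claim.** *If $Z_I$ has a recessed point, then it has a point $t$ such that the following hold for all but at most 10 windows $J$.*

1. *No ray from $t$ through another point of $Z_I$ meets $\operatorname{conv}Z'_J$.*
2. *For some $u,v\in Z_I$, the set $\operatorname{conv}Z'_J$ lies in the interior of the convex cone with apex $t$ spanned by $u$ and $v$.*

If some point of $Z_I$ precedes all of $A$ under $\prec$, let $t$ be the rightmost such point. It is recessed, because $[tb_1]$ meets the segment $a^+a^-$ to the right of $t$. If there is no such point, let $t$ be any recessed point.

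Every $z\in Z_I\cap K_t$ other than $t$ satisfies $t\prec z$. By (Z2) and the choice of $t$, it belongs to $A_I$. So there are at most 10 such points $z$, and condition 1 fails for at most 10 windows.

Let $J$ satisfy condition 1. If such a point $z$ exists, then $\operatorname{conv}Z'_J$ lies strictly above or strictly below $[tz]$. Condition 2 then holds with the pair $a^+,z$ or the pair $z,a^-$, respectively. If no such $z$ exists, a segment $uv$ witnessing that $t$ is recessed meets $K_t$ but has both endpoints outside it. Condition 2 then holds with this pair. The claim follows.

### Step 3. Some window has no recessed point

Suppose that every $Z_I$ and, in the mirror sense, every $Z'_J$ has a recessed point. Since $2\cdot10\cdot21<21^2$, some pair $(I,J)$ satisfies conditions 1 and 2 on both sides. Let $t\in Z_I$ and $t'\in Z'_J$ be the corresponding points.

Choose $u,v\in Z_I$ and $u',v'\in Z'_J$ as in condition 2. The segments $tu$, $tv$, $t'u'$ and $t'v'$ are edges of the convex hull of these six points, so that hull is a hexagon. Make the choice for which the hexagon contains the fewest points of $P$.

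Suppose it contains a further point $y$. By Step 1 and symmetry, we may assume $y\in Z_I$. The ray $ty$ splits the cone spanned by $u,v$ and misses $\operatorname{conv}Z'_J$. We can therefore replace $u$ or $v$ by $y$ while preserving condition 2. This contradicts minimality.

So the hexagon is a 6-hole containing $t\prec t'$, which is impossible. By left-right symmetry, we may now fix a window $I$ such that $Z_I$ has no recessed point.

### Step 4. The hole

The points $a^\pm$ are vertices of $\operatorname{conv}Z_I$ by (Z3). Any other point of $Z_I$ that is not a vertex would be recessed. Hence $Z_I$ is a hole.

It has at least ten points, so it is an antichain. It is therefore linearly ordered by $\rhd$, from $a^+$ down to $a^-$. By (F2) and the definition of $Z_I$,

$$\text{every }y\in P_0\text{ with }a^+\rhd y\rhd a^-\text{ belongs to }Z_I.\tag{3}$$

Fix $b\in B$. If $p\rhd q\rhd r$ in $Z_I$, then $[qb]$ meets the segment $pr$. It does so to the left of $q$, because $q$ is not recessed. Thus

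$$q\text{ lies inside the triangle }pbr.\tag{4}$$

By (3), it remains to prove that the fifth and sixth points of $A_I$ are minimal. Let $a$ be one of them, and suppose $z\prec a$.

Since $Z_I$ is an antichain, $z\notin Z_I$. By (3) and up-down symmetry, assume that $a^+\rhd z$ fails. The relation $z\rhd a^+$ also fails, since $a^+$ is above $[za]\in\Delta$. Finally, $a^+\prec z$ would imply $a^+\prec a$. Therefore $z\prec a^+$.

Let $H$ be the part of $Z_I$ from $a^+$ to $a$, inclusive. It has at least five points. Every intermediate $p\in H$ is below $[za^+]$ and above $[za]$, so $[zp]\in\Delta$. Since $p\prec z$ would imply $p\prec a$, we obtain $z\prec H\prec b$.

For $p\rhd q$ in $H$, the point $p$ is above both $[zq]$ and $[qb]$, while $z$ is left of $q$ and $b$ is right of $q$. So the line $pq$ separates $z$ from $b$.

By (4), the line through two consecutive points of $H$ has the rest of $H$ on the side opposite to $b$. Also by (4), the line $a^+a$ has the rest of $H$ on the same side as $b$. Consequently, $z$ lies beyond the edge $a^+a$ of $\operatorname{conv}H$ and beyond no other edge.

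Among the points of $P\setminus\{a^+,a\}$ in the closed triangle $za^+a$, choose $y$ nearest to the line $a^+a$. Then $y\notin H$, and $H\cup\{y\}$ is a hole with at least six points. So $y$ is incomparable with $a^+$ and with $a$. In particular, $y\ne z$.

By (F3), the line $[zy]$ belongs to $\Delta$. It has $a^+$ above it and $a$ below it, so (F2) gives $a^+\rhd y\rhd a$. By (3), $y\in H$, a contradiction. $\square$

**Proof of Proposition 3.** Take $w_0$ from Lemma 5 with $k=210$, and put $c_0=1/(2w_0)$. If $s\le2w_0$, a one-point hole suffices. Otherwise put $e=\lfloor s/(2w_0)\rfloor$.

If $A_0$ has at least $w_0$ non-minimal points, let $U$ consist of $w_0$ of them. If not, $A_0$ has at least $s/2$ minimal points, and these are linearly ordered by $\rhd$. In that case, let $U$ consist of those in positions $e,2e,\dots,w_0e$. Choose $W\subseteq B_0$ in the same way, with "maximal" in place of "minimal".

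Let $R$ consist of $U$, $W$ and all inner points. Lemmas 5 and 6 give points $a\rhd a'$ in $R$, say both minimal, and a hole containing them and all points between them under $\rhd$.

The only minimal points in $R$ are those chosen in the second case for $U$. So the hole contains at least $e+1\ge c_0s$ points of $A_0$. $\square$

## 6. Counting hexagons

We use the following theorem of Chazelle and Friedman [6].

**Cutting lemma.** *There is an absolute constant $C_1\ge1$ such that, for any $N$ lines and any $1<r<N$, the plane can be subdivided into at most $C_1r^2$ possibly unbounded triangles, the interior of each meeting at most $N/r$ of the lines.*

**Proof of Theorem 2.** Put $L=K\ell$, where $K$ is a sufficiently large absolute integer constant, and put $C=2K$. Apply the cutting lemma to the dual lines of $P'$ with $r=N/L$.

A vertex of $P'$ on the boundary of a cell is either a corner of the cell or lies on a line crossing its interior. So each cell has at most $2L+3$ such vertices. For large $K$, at least
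$$\binom N2-(2L+3)\,\frac{C_1N^2}{L^2}\ \ge\ \frac{N^2}4$$
vertices therefore lie in the interiors of cells.

Put $\gamma=1/(8C_1)$. Call a cell *rich* if its interior contains at least $\gamma L^2$ vertices of $P'$. The other cells contain at most $N^2/8$ interior vertices in total, and any cell contains at most $L^2/2$. Hence there are at least $N^2/(4L^2)$ rich cells.

We show that the interior of each rich cell contains a line through two vertices of a 6-hole of $P$.

Inside that interior, choose a compact convex polygon $\Delta$ containing the cell's interior vertices of $P'$. Choose it generically, with no vertex of $P$ on its boundary and no corner on a dual line.

Put $M=\lceil9/\gamma\rceil$, and assume $K\ge M$. Choose $M$ division points on $\partial\Delta$, none on a dual line, so that each resulting arc contains at most $3L/M$ endpoints of chords of $P'$. The number of pairs of chords with endpoints in a common arc is at most
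$$\frac M2\left(\frac{3L}M\right)^2\le\frac{\gamma L^2}2 .$$

Every other crossing pair has its endpoints in four distinct arcs. By the pigeonhole principle, some two interlacing pairs of arcs account for at least $\gamma L^2/(2M^4)$ crossing pairs. The chords joining these two pairs of arcs form two families, each of size at least $\gamma L/(2M^4)$. Every chord of one family crosses every chord of the other.

All chords of a family split the division points into the same two parts. Keep at least half of each family, so that the same part lies above all its dual lines. Because the arcs interlace, all four combinations of sides occur among the division points. So some division point $\lambda^+$ lies above all the kept dual lines, and another, $\lambda^-$, lies below them all. This defines a frame in which all the kept points belong to $P_0$.

In the original plane, sweep a vertical line from the left until it has passed half of one family. At least half of the other family remains on its right. This gives subsets $A_0\prec B_0$ of $P'$, of a common size
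$$s\ge\frac{\gamma L}{8M^4}.$$
For large $K$ we have $c_0s>\ell$. By Proposition 3 and the hypothesis on $P'$, the frame is not hexagon-free, as required.

Different cells give different pairs of points, and a 6-hole contains 15 pairs. So $P$ has at least $N^2/(60K^2\ell^2)$ six-holes. $\square$

**Proof of Theorem 1.** Let $n=|P|$ be large, and put $\ell=\lceil n^{1/7}\rceil$. Take a maximal family of $\ell$-holes with pairwise disjoint vertex sets.

If the family covers at least $n/2$ points, its members contain at least
$$\frac n{2\ell}\binom\ell6=\Omega(n\ell^5)=\Omega(n^{12/7})$$
distinct 6-holes.

Otherwise, let $P'$ be the set of uncovered points, so that $|P'|>n/2$. By maximality, every hole of $P$ contains fewer than $\ell$ points of $P'$. Theorem 2 then gives $\Omega(n^2/\ell^2)=\Omega(n^{12/7})$ six-holes.

For the finitely many remaining $n\ge30$, we have $h_6(n)\ge1$ by [9]. Decreasing $c$ if necessary completes the proof. $\square$
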